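\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\Ut}{\mathcal{U}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Uniform classification of Orlicz spaces]{On the uniform classification of Orlicz spaces and variable exponent Lebesgue spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
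We decide whether uniformly homeomorphic Orlicz spaces must be linearly isomorphic. For separable Orlicz sequence spaces the answer is positive: a Banach space with a subsymmetric basis that is uniformly homeomorphic to one of them is isomorphic to it. For function spaces the answer is negative: there are continuum many reflexive Orlicz spaces over $[0,1]$ that are mutually uniformly homeomorphic and pairwise nonisomorphic. We also prove that the essential range of the exponent, suitably adjusted at the point $2$, is a complete uniform invariant for Lebesgue spaces over $[0,1]$ with bounded variable exponent.
\end{abstract}
\maketitle

\section{Introduction}\noindent
A Banach space is both a vector space and a uniform space, and a central problem of nonlinear functional analysis is to find out how much of the first structure can be recovered from the second. Ribe \cite{Ribe1976} showed that uniformly homeomorphic spaces have the same finite-dimensional subspaces up to a fixed distortion. The passage from this local information to the isomorphic type has been understood only for a few classes of spaces. We refer to \cite[Chapter~10]{BL} for background.

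The Lebesgue spaces were the first to be examined. Lindenstrauss \cite{Lin1964} and Enflo \cite{Enflo} proved that the uniform structure of $L_p$ or $\ell_p$ determines $p$. Johnson, Lindenstrauss and Schechtman \cite{JLS1996} showed that a Banach space uniformly homeomorphic to $\ell_p$, $1<p<\infty$, is isomorphic to it. This result was extended to finite sums of $\ell_p$-spaces with $p\ne2$ in \cite{JLS1996,KR}. In the opposite direction, Ribe \cite{Ribe1984} constructed separable spaces that are uniformly homeomorphic and not isomorphic. His method was developed in \cite{AL,Benyamini,JLS1996,Kalton2013}. The examples of this kind that we know are obtained from infinite direct sums or Tsirelson-like norms, and none of them is a pair of rearrangement invariant function spaces.

The natural next step is to replace $t^p$ with an Orlicz function, or to let $p$ depend on the point. For Orlicz sequence spaces, the closest result we know is due to Borel-Mathurin \cite{BM}, who used the Szlenk index to obtain numerical invariants under uniform homeomorphisms. Such indices do not determine the isomorphic type. For variable exponent Lebesgue spaces, the essential range of the exponent is a lattice invariant \cite{HR}, and the characterization by Ansorena and Bello \cite{AB} of their complemented subsymmetric basic sequences makes it a linear invariant away from the point $2$. To our knowledge, it has remained open whether uniformly homeomorphic Orlicz spaces are isomorphic, and which variable exponent Lebesgue spaces are uniformly homeomorphic.

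In this paper we answer both questions. Two separable Orlicz sequence spaces are uniformly homeomorphic only if they are isomorphic, with no assumption on the Orlicz functions (Theorem~\ref{thm:sequence}). The corresponding statement for reflexive Orlicz function spaces is false, and a single uniform class can contain continuum many isomorphic types of them (Theorem~\ref{thm:function}). For bounded exponents $P$, $Q\colon[0,1]\to[1,\infty)$, neither equal to $1$ almost everywhere, $L_P$ and $L_Q$ are uniformly homeomorphic if and only if the essential ranges of $P$ and $Q$ agree outside $\{2\}$ (Theorem~\ref{thm:variable}). We do not obtain a complete invariant for Orlicz function spaces, and we do not treat unbounded exponents.

Our rigidity results rest on the key idea of \cite{AB}. There, a complemented disjoint sequence is studied together with its projecting functionals. Compactness attaches an Orlicz function to each of the two sequences, as in the classical theory of Lindenstrauss and Tzafriri \cite[Chapter~4]{LT1}, and the two functions are then played against each other. We show that this pair of functions can be built from finite pieces of the sequence, even when the pieces are unrelated to one another and only the trace of the projection is controlled. This much information survives a uniform homeomorphism. Our uniform homeomorphisms are built with Ribe's method. The point in the Orlicz case is that an almost periodic change of exponent can be almost undone by a change of measure.

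The paper is arranged as follows. Section~\ref{sec:prelim} fixes the terminology and contains the linearization argument. The pair of Orlicz functions is constructed in Section~\ref{sec:pairs}, and the machinery for producing uniform homeomorphisms is set up in Section~\ref{sec:Mazur}. The main results are proved in Section~\ref{sec:Orlicz}, for Orlicz spaces, and in Section~\ref{sec:variable}, for variable exponents.

\section{Musielak--Orlicz spaces and coarse Lipschitz maps}\label{sec:prelim}\noindent
All Banach spaces are real, and all measure spaces are standard and $\sigma$-finite. An \emph{Orlicz function} is a nonzero convex function $M\colon[0,\infty)\to[0,\infty)$ with $M(0)=0$. A \emph{Musielak--Orlicz function} over $(\Omega,\mu)$ is a measurable map $\varphi\colon\Omega\times[0,\infty)\to[0,\infty)$ such that each $\varphi(\omega,\cdot)$ is an Orlicz function. We put
\[
\rho_\varphi(f)=\int_\Omega\varphi(\omega,\abs{f(\omega)})\,d\mu(\omega),\qquad
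\norm{f}_\varphi=\inf\{\lambda>0\colon\rho_\varphi(f/\lambda)\le1\},
\]
and $L_\varphi=\{f\colon\norm{f}_\varphi<\infty\}$. The same notation applies to the conjugate function
\[
\varphi^*(\omega,s)=\sup_{t\ge0}\,(st-\varphi(\omega,t)),
\]
which may take the value $\infty$. In both cases $\norm{f}\le1$ if and only if $\rho(f)\le1$, and $\norm{f}\le\max\{1,\rho(f)\}$. We refer to \cite{Musielak} for these spaces.

Given an Orlicz function $M$ and an interval $I$, the choice $\varphi(\omega,t)=M(t)$ gives the Orlicz function space $L_M(I)$. Over $\NN$ it gives $\ell_M$, and we denote by $h_M$ the closed span of the unit vectors in $\ell_M$. So, $h_M=\ell_M$ whenever $\ell_M$ is separable. An \emph{exponent} will be a bounded measurable function $P\colon\Omega\to[1,\infty)$. The choice $\varphi(\omega,t)=t^{P(\omega)}$ gives the variable exponent Lebesgue space $L_P$. We denote by $R(P)$ the essential range of $P$.

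If $Y$ is $h_M$ or $L_P$, and $\varphi$ is the function that defines it, then $Y^*=L_{\varphi^*}$ under the integral pairing, and
\[
\norm{v}_{\varphi^*}\le\norm{v}_{Y^*}\le2\norm{v}_{\varphi^*}.
\]

A basis $(e_i)_{i=1}^\infty$ of a Banach space $E$ is \emph{subsymmetric} if it is unconditional and equivalent to its subsequences. After renorming (see \cite{Ansorena}), we always assume that it is normalized, $1$-unconditional and isometrically equivalent to its subsequences. For $a$, $b\in c_{00}$ we write $\norm{a}_E=\norm{\sum a_ie_i}$ and $\norm{b}_{E^*}=\norm{\sum b_ie_i^*}$.

A map $f$ between Banach spaces is \emph{coarse Lipschitz} with constant $L$ if
\[
\norm{f(x)-f(x')}\le L\norm{x-x'}+L
\]
for all $x$ and $x'$. We say that $X$ is a \emph{coarse retract} of $Y$ if there are coarse Lipschitz maps $f\colon X\to Y$ and $g\colon Y\to X$ such that $g\circ f-\Id_X$ is bounded. If $f\circ g-\Id_Y$ is bounded as well, we say that $X$ and $Y$ are \emph{coarse Lipschitz equivalent}. Uniformly continuous maps between Banach spaces are coarse Lipschitz, so uniformly homeomorphic spaces are coarse Lipschitz equivalent. A complemented subspace of a coarse retract of $Y$ is a coarse retract of $Y$.

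We will use three classical theorems.

\begin{theorem}[Lindenstrauss, see {\cite[Theorem~7.2]{BL}}]\label{thm:Lin}
Let $Z_0$ be a closed subspace of a Banach space $Z$, and let $E$ be finite-dimensional. If $g\colon Z\to E$ is $L$-Lipschitz and its restriction to $Z_0$ is linear, then this restriction extends to a linear map $Z\to E$ of norm at most $L$.
\end{theorem}

\begin{theorem}[Krivine, see {\cite[Theorem~1.f.14]{LT2}}]\label{thm:Krivine}
If $T$ is a bounded operator between Banach lattices and $K_G$ is Grothendieck's constant, then for every finite family $(x_i)$,
\[
\Big\|\Big(\sum\abs{Tx_i}^2\Big)^{1/2}\Big\|\le K_G\norm{T}\Big\|\Big(\sum\abs{x_i}^2\Big)^{1/2}\Big\|.
\]
\end{theorem}

\begin{theorem}[{\cite[Section~7]{JMST}}]\label{thm:JMST}
If two reflexive Orlicz function spaces over $[0,1]$ are isomorphic, then they coincide, and their norms are equivalent.
\end{theorem}

The next lemma is a variant of the linearization technique of Heinrich and Mankiewicz \cite{HM}. We ask only for a large trace, and in return we need no reflexivity.

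\begin{lemma}\label{lem:linear}
Let $E$ be an $n$-dimensional normed space and $Y$ be a Banach space. Let $f\colon E\to Y$ and $g\colon Y\to E$ be coarse Lipschitz with constant $L$, and suppose that $g\circ f-\Id_E$ is bounded. Then there are linear maps $T\colon E\to Y$ and $S\colon Y\to E$ with
\[
\norm{T}\le2L,\quad\norm{S}\le L,\quad\tr(ST)\ge n/4.
\]
\end{lemma}

\begin{proof}
Let $Z$ be the ultrapower of $Y$ along a free ultrafilter $\Ut$ over $\NN$. The formulas
\[
\tilde f(x)=\big(f(kx)/k\big)_\Ut,\qquad\tilde g\big((y_k)_\Ut\big)=\lim_\Ut g(ky_k)/k
\]
define $L$-Lipschitz maps $\tilde f\colon E\to Z$ and $\tilde g\colon Z\to E$ with $\tilde g\circ\tilde f=\Id_E$. Let $f_1$ be the convolution of $\tilde f$ with a smooth compactly supported probability density. Then $f_1$ is $L$-Lipschitz and continuously differentiable, and $f_1-\tilde f$ is bounded. Hence $h=\tilde g\circ f_1$ is Lipschitz and $h-\Id_E$ is bounded. Fix coordinates in $E$. By the fundamental theorem of calculus, the average of $\tr Dh$ over $[-R,R]^n$ tends to $n$ as $R\to\infty$. So, there is a point $x$ at which $h$ is differentiable and $\tr Dh(x)>n/2$.

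Set $T_0=Df_1(x)$, so that $\norm{T_0}\le L$. The map
\[
g_0\colon Z\to E,\qquad g_0(z)=\lim_\Ut k\big(\tilde g(f_1(x)+z/k)-h(x)\big),
\]
is $L$-Lipschitz and satisfies $g_0\circ T_0=Dh(x)$. In particular, it is linear on $T_0(E)$. By Theorem~\ref{thm:Lin} there is a linear map $S_0\colon Z\to E$ with $\norm{S_0}\le L$ and $\tr(S_0T_0)>n/2$.

Write $T_0=(T_k)_\Ut$ with $T_k\colon E\to Y$ linear. Then $\lim_\Ut\norm{T_k}\le L$. The nuclear norm of $T_k$ is
\[
\nu(T_k)=\sup\{\tr(ST_k)\colon S\colon Y\to E\text{ linear},\ \norm{S}\le1\}.
\]
Pick $\phi_1,\dots,\phi_m\in B_{E^*}$ whose absolutely convex hull contains $\frac12B_{E^*}$. We can write $T_k=\sum_{j=1}^m\phi_j\otimes z_{j,k}$ with $\sum_j\norm{z_{j,k}}\le2\nu(T_k)+1/k$. If $z_j=(z_{j,k})_\Ut$, then
\[
\frac n2<\tr(S_0T_0)=\sum_{j=1}^m\phi_j(S_0z_j)\le2L\lim_\Ut\nu(T_k).
\]
Thus some $T=T_k$ satisfies $\norm{T}\le2L$ and $\nu(T)>n/(4L)$, and the existence of $S$ follows.
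\end{proof}

\section{Pairs of Orlicz functions generated by coarse retracts}\label{sec:pairs}\noindent
Throughout this section, $Y$ is an Orlicz sequence space $h_N$ or a variable exponent Lebesgue space, and $\varphi$ is the function that defines it. Besides, $E$ is a coarse retract of $Y$ with a subsymmetric basis $(e_i)_{i=1}^\infty$ that is \emph{not} equivalent to the canonical basis of $\ell_2$.

The first step is to pass to disjoint sequences. For linear embeddings, alternatives of this type between $\ell_2$ and disjointness are well known (see \cite{JMST,Kalton1993,ABPos}).

\begin{lemma}\label{lem:disjoint}
There is $c>0$ with the following property. For every $k\in\NN$ there are nonnegative functions $(u_i)_{i=1}^k$ in $Y$ and $(v_i)_{i=1}^k$ in $Y^*$ such that each of the two families is disjointly supported, $\int u_iv_i\,d\mu\ge c$ for all $i$, and
\begin{equation}\label{eq:upper}
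\Big\|\sum_{i=1}^ka_iu_i\Big\|_\varphi\le\frac12\norm{a}_E,\qquad
\Big\|\sum_{i=1}^kb_iv_i\Big\|_{\varphi^*}\le\frac12\norm{b}_{E^*}
\end{equation}
for all $a$, $b\in\RR^k$.
\end{lemma}

\begin{proof}
Let $f\colon E\to Y$ and $g\colon Y\to E$ witness that $E$ is a coarse retract of $Y$, both with constant $L$. Fix $n$, and let $E_n=[e_1,\dots,e_n]$. We apply Lemma~\ref{lem:linear} to $f|_{E_n}$ and to the composition of $g$ with the basis projection onto $E_n$. Set $x_i=Te_i$, $y_i=S^*e_i^*$ and $C=2K_GL$. By Theorem~\ref{thm:Krivine},
\begin{equation}\label{eq:square}
\Big\|\Big(\sum a_i^2x_i^2\Big)^{1/2}\Big\|_Y\le C\norm{a}_E,\qquad
\Big\|\Big(\sum b_i^2y_i^2\Big)^{1/2}\Big\|_{Y^*}\le C\norm{b}_{E^*}.
\end{equation}
The numbers $\int x_iy_i\,d\mu$ are at most $C^2$, and their sum is at least $n/4$. Therefore, the set
\[
\Gamma_n=\Big\{i\le n\colon\int x_iy_i\,d\mu\ge\frac18\Big\}
\]
has at least $n/(8C^2)$ elements.

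Put $\eta=1/(16k)$. We claim that, for some $n$, the set $\Gamma_n$ has a subset with $k$ elements such that $\int\abs{x_iy_j}\,d\mu\le\eta$ whenever $i\ne j$ belong to it. Suppose not, and fix $m\in\NN$. By Ramsey's theorem, for $n$ large there is an enumeration $i_0,\dots,i_m$ of some distinct elements of $\Gamma_n$, in increasing or in decreasing order, such that
\[
\int\abs{x_{i_l}y_{i_{l'}}}\,d\mu>\eta,\qquad 0\le l<l'\le m.
\]
By Minkowski's inequality and \eqref{eq:square}, for all scalars $(a_l)_{l=0}^{m-1}$,
\[
\eta\Big(\sum_{l=0}^{m-1}a_l^2\Big)^{1/2}\le\int\abs{y_{i_m}}\Big(\sum_{l=0}^{m-1}a_l^2x_{i_l}^2\Big)^{1/2}d\mu\le C^2\Big\|\sum_{l=0}^{m-1}a_le_{i_l}\Big\|.
\]
In the same way, integrating against $\abs{x_{i_0}}$,
\[
\eta\Big(\sum_{l=1}^mb_l^2\Big)^{1/2}\le C^2\Big\|\sum_{l=1}^mb_le_{i_l}^*\Big\|.
\]
Since $m$ is arbitrary and the basis is subsymmetric, both $(e_i)$ and $(e_i^*)$ dominate the canonical basis of $\ell_2$. So $(e_i)$ is equivalent to it, and this contradiction proves the claim.

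Relabel the $k$ indices given by the claim as $1,\dots,k$, keeping their order. This does not affect \eqref{eq:square}. The sets
\[
A_i=\Big\{\omega\colon\abs{x_i(\omega)}>\sum_{j\le k,\ j\ne i}\abs{x_j(\omega)}\Big\},\qquad i=1,\dots,k,
\]
are pairwise disjoint, and $\int_{A_i}\abs{x_iy_i}\,d\mu\ge1/8-k\eta=1/16$. The functions $u_i=\abs{x_i}\chi_{A_i}/(2C)$ and $v_i=\abs{y_i}\chi_{A_i}/(2C)$ satisfy the conclusion with $c=1/(64C^2)$.
\end{proof}

\begin{proposition}\label{prop:pair}
There are $c>0$, nonnegative sequences $(u_m)_{m=1}^\infty$ in $Y$ and $(v_m)_{m=1}^\infty$ in $Y^*$, and convex $1$-Lipschitz functions $F$, $G\colon[0,1]\to[0,1]$ that vanish at zero, with the following properties.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item\label{it:a} $\rho_\varphi(u_m)\le1$, $\rho_{\varphi^*}(v_m)\le1$ and $\int u_mv_m\,d\mu\ge c$ for all $m$.
\item\label{it:b} For all $m$ and all $t\in[0,1]$,
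\[
\abs{\rho_\varphi(tu_m)-F(t)}\le2^{-m},\qquad\abs{\rho_{\varphi^*}(tv_m)-G(t)}\le2^{-m}.
\]
\item\label{it:c} If $a$, $b\in c_{00}$ satisfy $\norm{a}_E\le1$ and $\norm{b}_{E^*}\le1$, then
\[
\sum_iF(\abs{a_i})\le1,\qquad\sum_iG(\abs{b_i})\le1.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\mathcal K$ be the set of all convex nondecreasing $1$-Lipschitz functions on $[0,1]$ that vanish at zero. It is compact in $\mathcal C([0,1])$. If $u$ and $v$ are among the functions provided by Lemma~\ref{lem:disjoint}, then $\rho_\varphi(2u)\le1$ and $\rho_{\varphi^*}(2v)\le1$. By convexity, the functions $t\mapsto\rho_\varphi(tu)$ and $t\mapsto\rho_{\varphi^*}(tv)$ belong to $\mathcal K$.

Fix $m$. If $k$ is large enough, then $m$ of the $k$ pairs provided by Lemma~\ref{lem:disjoint} yield points of $\mathcal K\times\mathcal K$ that are within $m^{-2}$ of one another. Let $(u_m,v_m)$ denote any one of these $m$ pairs, and let $(F_m,G_m)$ be its point of $\mathcal K\times\mathcal K$. Modulars are additive on disjointly supported functions. Hence, by \eqref{eq:upper} and subsymmetry,
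\[
\sum_{i=1}^mF_m(\abs{a_i})\le1+\frac1m,\qquad\sum_{i=1}^mG_m(\abs{b_i})\le1+\frac1m
\]
whenever $\norm{a}_E\le1$ and $\norm{b}_{E^*}\le1$. It remains to pass to a subsequence along which $(F_m,G_m)$ converges fast enough to some $(F,G)\in\mathcal K\times\mathcal K$.
\end{proof}

\section{Mazur maps}\label{sec:Mazur}\noindent
In this section, all Musielak--Orlicz functions are \emph{doubling}, that is, $\varphi(\omega,2t)\le D\varphi(\omega,t)$ for some constant $D$. Then each $\varphi(\omega,\cdot)$ is a bijection of $[0,\infty)$, and the unit sphere of $X=L_\varphi$ is
\[
S_X=\{f\colon\rho_\varphi(f)=1\}.
\]
We regard a direct sum of Musielak--Orlicz spaces as the Musielak--Orlicz space over the disjoint union of the measure spaces. We write $X^\infty$ for the sum, in this sense, of countably many copies of $X$.

Let $X=L_\varphi$ over $(\Omega,\mu)$ and $Y=L_\psi$ over $(\Lambda,\nu)$. Let $\sigma\colon\Lambda\to\Omega$ be a measurable bijection, up to null sets, such that both $\sigma$ and $\sigma^{-1}$ preserve null sets. Let $J$ be its Jacobian, so that $\int h\,d\mu=\int J\,(h\circ\sigma)\,d\nu$ for all $h\ge0$. For $y\in\Lambda$, let $\kappa_y$ be the odd increasing bijection of $\RR$ determined by
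\begin{equation}\label{eq:kappa}
\psi(y,\kappa_y(t))=J(y)\,\varphi(\sigma(y),t),\qquad t\ge0.
\end{equation}
The formula $\Phi(f)(y)=\kappa_y(f(\sigma(y)))$ defines a bijection $\Phi\colon X\to Y$ with $\rho_\psi\circ\Phi=\rho_\varphi$. In particular, $\Phi(S_X)=S_Y$.

\begin{definition}
We call such a $\Phi$ a \emph{Mazur map}. It has \emph{distortion at most $\varepsilon$} if, for almost every $y$, the function $s\mapsto\log\kappa_y(e^s)$ and its inverse are $e^\varepsilon$-Lipschitz. We say that $X$ and $Y$ are \emph{Mazur-close}, and we write $X\asymp Y$, if for every $\varepsilon>0$ there is a Mazur map from $X$ onto $Y$ with distortion at most $\varepsilon$.
\end{definition}

Inverses and direct sums of Mazur maps with distortion at most $\varepsilon$ are of the same kind. A composition of Mazur maps is a Mazur map, and the bounds for the distortions add up. Hence $\asymp$ is an equivalence relation, and $X\asymp Y$ implies $X^\infty\asymp Y^\infty$. The definition is in the spirit of the close spaces of Kalton \cite{Kalton2013}.

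\begin{lemma}\label{lem:Holder}
Let $\Phi\colon X\to Y$ be a Mazur map with distortion at most $\varepsilon\le\log2$, and put $\alpha=e^{-\varepsilon}$. Then
\[
\norm{\Phi(f)-\Phi(g)}\le12\norm{f-g}^\alpha,\qquad f,g\in S_X.
\]
\end{lemma}

\begin{proof}
Each $\kappa=\kappa_y$ satisfies $r^2\kappa(t)\le\kappa(rt)\le r^\alpha\kappa(t)$ for $0\le r\le1$ and $t\ge0$. We claim that, for $a$, $b\in\RR$ and $0<\delta\le1$,
\begin{equation}\label{eq:pointwise}
\abs{\kappa(a)-\kappa(b)}\le4\delta^\alpha\kappa(m),\qquad m=\max\{\abs a,\abs b,\abs{a-b}/\delta\}.
\end{equation}
We may assume that $a>0$ and $\abs b\le a$. Put $\vartheta=(a-b)/a$, so that $\vartheta a/m\le\delta$. If $\vartheta\ge1/2$, the left-hand side of \eqref{eq:pointwise} is at most
\[
2\kappa(a)\le2(a/m)^\alpha\kappa(m)\le2(2\delta)^\alpha\kappa(m).
\]
If $\vartheta<1/2$, it is at most
\[
\big(1-(1-\vartheta)^2\big)\kappa(a)\le2\vartheta^\alpha(a/m)^\alpha\kappa(m)\le2\delta^\alpha\kappa(m).
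\]
This proves the claim.

Let $\delta=\norm{f-g}>0$. The lemma is trivial if $\delta>1$. Otherwise, the function $m=\max\{\abs f,\abs g,\abs{f-g}/\delta\}$ has modular at most $3$, whence $\norm{\Phi(m)}\le3$. By \eqref{eq:pointwise}, $\abs{\Phi(f)-\Phi(g)}\le4\delta^\alpha\Phi(m)$.
\end{proof}

Let $0<\alpha\le1$ and let $I$ be an interval of length one. A \emph{$(K,\alpha)$-isotopy} from $S_X$ to $S_Y$ is a family $(h_t)_{t\in I}$ of bijections from $S_X$ onto $S_Y$ such that
\[
\norm{h_t(x)-h_{t'}(x')}\le K\big(\norm{x-x'}+\abs{t-t'}\big)^\alpha
\]
for all $x$, $x'\in S_X$ and $t$, $t'\in I$, and such that $(h_t^{-1})_{t\in I}$ satisfies the same estimate. Composing a $(K,\alpha)$-isotopy with a $(K',\alpha')$-isotopy, for each value of $t$, yields a $((K+1)(K'+1),\alpha\alpha')$-isotopy. Since $\norm{x-x'}+\abs{t-t'}\le3$, we can always lower $\alpha$ at the cost of replacing $K$ with $3K$.

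The following lemma isolates the gluing procedure of Ribe \cite{Ribe1984} (see also \cite{Benyamini,Kalton2013}).

\begin{lemma}\label{lem:glue}
Let $X$ and $Y$ be Banach spaces, and put $\alpha_j=1-1/(j+2)$. Suppose that there are a constant $K$ and a family $(h_t)_{t\ge0}$ such that $(h_t)_{j\le t\le j+1}$ is a $(K,\alpha_j)$-isotopy from $S_X$ to $S_Y$ for each $j=0,1,\dots$. Then $X$ and $Y$ are uniformly homeomorphic.
\end{lemma}

\begin{proof}
Define $H(0)=0$ and
\[
H(x)=\norm{x}\,h_{\log^+\norm{x}}(x/\norm{x}),\qquad x\ne0.
\]
This is a norm-preserving bijection from $X$ onto $Y$, and its inverse is given by the same formula with $h_t^{-1}$ in place of $h_t$. So, it suffices to prove that $H$ is uniformly continuous.

Let $r=\norm{x}\ge r'=\norm{x'}$ and $d=\norm{x-x'}$. If $d\ge r/2$, then $\norm{H(x)-H(x')}\le2r\le4d$. Suppose that $d<r/2$, so that $r'>r/2$. Put $t=\log^+r$, $t'=\log^+r'$ and $j=\lfloor t'\rfloor$. Then $j\le t'\le t<j+2$, and
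\[
\norm{\frac xr-\frac{x'}{r'}}+\abs{t-t'}\le\frac{2d}r+\frac{d}{r'}\le\frac{4d}r.
\]
Passing through the point $(x'/r',j+1)$ if $t>j+1$, we obtain
\[
\norm{H(x)-H(x')}\le d+4Kr\Big(\frac{4d}r\Big)^{\alpha_j}\le d+16K\,r^{1-\alpha_j}d^{\alpha_j}.
\]
Finally, $r^{1-\alpha_j}\le e$ because $r\le e^{j+2}$, and $d^{\alpha_j}\le d+\sqrt d$.
\end{proof}

To connect two Mazur maps by an isotopy we combine the Whitehead rotation trick with the Eilenberg swindle.

\begin{proposition}\label{prop:swindle}
If $X\asymp Y$ and $Z\asymp X^\infty$, then $X\oplus Z$ and $Y\oplus Z$ are uniformly homeomorphic.
\end{proposition}

\begin{proof}
Regard the elements of $W=X\oplus X^\infty$ as sequences $(x_0,x_1,\dots)$ in $X$. Given $t\in[-1,1]$, consider the rotation
\[
(x,x')\mapsto\Big(x\cos\frac{\pi t}2-x'\sin\frac{\pi t}2,\ x\sin\frac{\pi t}2+x'\cos\frac{\pi t}2\Big).
\]
Let $R_t$ be the operator on $W$ that applies it to each pair $(x_{2i},x_{2i+1})$, $i\ge0$. Let $R'_t$ be the operator that fixes $x_0$ and applies it to each pair $(x_{2i+1},x_{2i+2})$, $i\ge0$. These operators have norm at most $3$, their inverses are $R_{-t}$ and $R'_{-t}$, and they are $\pi$-Lipschitz functions of $t$. Therefore, the maps
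\[
\hat R_t(x)=\frac{R_tx}{\norm{R_tx}},\qquad\hat R'_t(x)=\frac{R'_tx}{\norm{R'_tx}},\qquad0\le t\le1,
\]
form $(K_0,1)$-isotopies of $S_W$ for an absolute constant $K_0$. Note that $R_1$ and $R'_1$ are isometries.

Put $\varepsilon_j=1/(11(j+2))$ for $j\ge0$. Choose Mazur maps $\phi_j\colon X\to Y$ and $w_j\colon Z\to X^\infty$ with distortion at most $\varepsilon_j$. Fix $j$. The Mazur map $v=\phi_j^{-1}\phi_{j+1}$ of $X$ has distortion at most $2\varepsilon_j$, and so do the coordinatewise maps
\[
A=(v,\Id,v,\Id,\dots),\qquad B=(\Id,v,\Id,v,\dots)
\]
of $W$. Define bijections of $S_W$ by
\[
H_t=\big(A\hat R_tA^{-1}\hat R_t^{-1}\big)\big(B\hat R'_tB^{-1}(\hat R'_t)^{-1}\big),\qquad0\le t\le1.
\]
Then $H_0=\Id$ and
\[
H_1=(v,v^{-1},v,v^{-1},\dots)\circ(\Id,v,v^{-1},v,\dots)=(v,\Id,\Id,\dots).
\]
Consequently, the maps
\[
h_{j+t}=(\phi_j\oplus\Id_Z)(\Id_X\oplus w_j)^{-1}H_t\,(\Id_X\oplus w_j),\qquad0\le t\le1,
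\]
satisfy $h_j=\phi_j\oplus\Id_Z$ and $h_{j+1}=\phi_{j+1}\oplus\Id_Z$. So, letting $j$ vary, we get a well-defined family $(h_t)_{t\ge0}$.

Each $h_{j+t}$ is a composition of four normalized rotations and seven Mazur maps, and the distortions of the latter add up to at most $11\varepsilon_j$. We have $e^{-11\varepsilon_j}\ge\alpha_j$. By Lemma~\ref{lem:Holder}, $(h_t)_{j\le t\le j+1}$ is a $(K,\alpha_j)$-isotopy for an absolute constant $K$. Now Lemma~\ref{lem:glue} applies.
\end{proof}

\begin{corollary}\label{cor:two}
If $X_1$, $X_2$, $Y_1$, $Y_2$ and $X_1^\infty$ are Mazur-close to one another, then $X_1\oplus X_2$ and $Y_1\oplus Y_2$ are uniformly homeomorphic.
\end{corollary}

\begin{proof}
By Proposition~\ref{prop:swindle}, $X_1\oplus X_2$ is uniformly homeomorphic to $Y_1\oplus X_2$. Since $Y_1\asymp X_1^\infty\asymp X_2^\infty$, the same proposition shows that $Y_1\oplus X_2$ is uniformly homeomorphic to $Y_1\oplus Y_2$.
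\end{proof}

\section{The uniform structure of Orlicz spaces}\label{sec:Orlicz}\noindent
We begin with sequence spaces. Here the vectors provided by Proposition~\ref{prop:pair} can be moved to disjoint positions, and a linear projection results.

\begin{theorem}\label{thm:retract}
Let $N$ be an Orlicz function, and let $E$ be a coarse retract of $h_N$ with a subsymmetric basis. Then $E$ is isomorphic to $h_F$ for some Orlicz function $F$. Moreover, $E$ is isomorphic either to $\ell_2$ or to a complemented subspace of $h_N$.
\end{theorem}

\begin{proof}
We may assume that the basis of $E$ is not equivalent to the canonical basis of $\ell_2$. Let $c$, $(u_m)$, $(v_m)$, $F$ and $G$ be as in Proposition~\ref{prop:pair}. Extend $F$ to an Orlicz function by putting $F(t)=F(1)+t-1$ for $t>1$. By \ref{it:c}, $\norm{a}_F\le\norm{a}_E$ for all $a\in c_{00}$.

To prove the reverse estimate, we apply Young's inequality to $su_m$ and $tv_m$, and we let $m\to\infty$. By \ref{it:a} and \ref{it:b},
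\[
c\,st\le F(s)+G(t),\qquad s,t\in[0,1].
\]
Let $a$, $b\in c_{00}$ satisfy $\norm{a}_F\le1$ and $\norm{b}_{E^*}\le1$. Then $\abs{a_i}\le2$ for all $i$, and
\[
\frac c2\sum_i\abs{a_ib_i}\le\sum_iF(\abs{a_i}/2)+\sum_iG(\abs{b_i})\le2.
\]
Hence $\norm{a}_E\le4/c$. So, $E$ is isomorphic to $h_F$.

For each $m$, restrict $u_m$ and $v_m$ to a finite subset of $\NN$ on which their pairing is at least $c/2$. Then translate these sets, together with the two vectors, so that they become pairwise disjoint. We keep the names $u_m$ and $v_m$. The modulars have not increased, so, for $0\le t\le1$,
\[
\rho_N(tu_m)\le F(t)+2^{-m},\qquad\rho_{N^*}(tv_m)\le G(t)+2^{-m}.
\]
By \ref{it:c}, for all $a$, $b\in c_{00}$,
\[
\Big\|\sum_ma_mu_m\Big\|_N\le2\norm{a}_E,\qquad\Big\|\sum_mb_mv_m\Big\|_{N^*}\le2\norm{b}_{E^*}.
\]
The first inequality shows that $e_m\mapsto u_m$ defines a bounded operator $U\colon E\to h_N$. The second one shows that the map $z\mapsto\sum_m\langle z,v_m\rangle e_m$, defined on $c_{00}$, extends to an operator $V\colon h_N\to E$ of norm at most $4$. The operator $VU$ is diagonal, with entries at least $c/2$. Since the basis is unconditional, $VU$ is invertible. Thus $U(E)$ is a complemented copy of $E$.
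\end{proof}

\begin{theorem}\label{thm:sequence}
Let $N$ be an Orlicz function, and let $E$ be a Banach space with a subsymmetric basis. The following are equivalent.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $E$ and $h_N$ are isomorphic.
\item $E$ and $h_N$ are uniformly homeomorphic.
\item $E$ and $h_N$ are coarse Lipschitz equivalent.
\end{enumerate}
In particular, uniformly homeomorphic separable Orlicz sequence spaces are isomorphic.
\end{theorem}

\begin{proof}
Only the implication from (iii) to (i) needs a proof. By Theorem~\ref{thm:retract}, we may assume that $E=h_F$ for an Orlicz function $F$. Applying that theorem in both directions, we see that each of $h_F$ and $h_N$ is isomorphic to $\ell_2$ or to a complemented subspace of the other. If one of them is isomorphic to $\ell_2$, then so is the other. Otherwise, each is isomorphic to a complemented subspace of the other. Both are isomorphic to their squares, so Pe{\l}czy\'nski's decomposition method yields $h_F\simeq h_N$.
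\end{proof}

We turn to function spaces. Fix $1<p<\infty$, and choose $c>0$ so small that $x(1-x)\ge c$ whenever $\abs{x-1/p}\le c$. For instance, we can take $p=3$ and $c=1/10$. Given $\theta=(\theta_k)_{k=1}^\infty\in\{-1,1\}^\NN$, we put
\[
\gamma_\theta(w)=\frac wp+c\sum_{k=1}^\infty\theta_k\sin(e^{-k}w),\qquad w\in\RR.
\]
Then $\abs{\gamma_\theta'-1/p}\le c$ and $\abs{\gamma_\theta''}\le c$. Hence $\gamma_\theta''\le\gamma_\theta'(1-\gamma_\theta')$, which means that $t\mapsto\exp\gamma_\theta(\log t)$ is concave. Its inverse is an Orlicz function, which we denote by $M_\theta$. Explicitly,
\[
M_\theta^{-1}(t)=t^{1/p}\exp\Big(c\sum_{k=1}^\infty\theta_k\sin(e^{-k}\log t)\Big),\qquad t>0.
\]
As $\gamma'_\theta$ takes values in a compact subset of $(0,1)$, both $M_\theta$ and $M_\theta^*$ are doubling. So, $L_{M_\theta}([0,1])$ is reflexive. Lacunary series of this kind were used to define Orlicz functions in \cite{JLS1980}. For our purposes it is important to place the series in the inverse function.

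\begin{lemma}\label{lem:OrliczClose}
For all $\theta$, $\theta'\in\{-1,1\}^\NN$ and every nondegenerate interval $I$, we have $L_{M_\theta}(I)\asymp L_{M_{\theta'}}((0,\infty))$.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$. Let us say that $\tau\in\RR$ is \emph{good} if
\[
e^{-\varepsilon}\le\frac{\gamma'_{\theta'}(w+\tau)}{\gamma'_\theta(w)}\le e^\varepsilon,\qquad w\in\RR.
\]
The series that defines $\gamma_\theta'$ converges absolutely and uniformly. So, there is $m$ such that $\tau$ is good provided that, for all $k\le m$, the number $\exp(ie^{-k}\tau)$ is close enough to $\theta_k\theta'_k$. The numbers $e^{-k}$ are linearly independent over the rationals. By Kronecker's theorem, the set of good numbers is unbounded below.

Split $I$ into bounded nondegenerate intervals $(I_j)_{j=1}^\infty$, and choose good numbers $\tau_j$ with $e^{-\tau_j}\abs{I_j}\ge1$. Split $(0,\infty)$ into consecutive intervals $I'_j$ of length $e^{-\tau_j}\abs{I_j}$. Let $\sigma$ map each $I'_j$ affinely onto $I_j$. Its Jacobian on $I_j'$ is $e^{\tau_j}$. By \eqref{eq:kappa}, the associated Mazur map satisfies
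\[
\log\kappa_y\big(e^{\gamma_\theta(w)}\big)=\gamma_{\theta'}(w+\tau_j),\qquad y\in I'_j,\ w\in\RR.
\]
Since $\tau_j$ is good, the derivative of $s\mapsto\log\kappa_y(e^s)$ lies in $[e^{-\varepsilon},e^\varepsilon]$.
\end{proof}

\begin{lemma}\label{lem:inequivalent}
If $\gamma_\theta-\gamma_{\theta'}$ is bounded on $[0,\infty)$, then the set $\Delta=\{k\colon\theta_k\ne\theta'_k\}$ is finite.
\end{lemma}

\begin{proof}
Suppose that $D=\gamma_\theta-\gamma_{\theta'}$ satisfies $\abs D\le B$ on $[0,\infty)$. We have
\[
D'(w)=2c\sum_{k\in\Delta}\theta_ke^{-k}\cos(e^{-k}w).
\]
Given a finite set $A\subseteq\Delta$, put $U(w)=\sum_{k\in A}\theta_ke^k\cos(e^{-k}w)$. By orthogonality, integration by parts and the Cauchy--Schwarz inequality,
\begin{align*}
c\abs A=\lim_{R\to\infty}\frac1R\int_0^RD'U&=-\lim_{R\to\infty}\frac1R\int_0^RDU'\\
&\le B\lim_{R\to\infty}\Big(\frac1R\int_0^R(U')^2\Big)^{1/2}=B\Big(\frac{\abs A}2\Big)^{1/2}.
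\end{align*}
Therefore $\abs A\le B^2/(2c^2)$.
\end{proof}

\begin{theorem}\label{thm:function}
The reflexive Orlicz spaces $L_{M_\theta}([0,1])$, $\theta\in\{-1,1\}^\NN$, are uniformly homeomorphic to one another. The spaces $L_{M_\theta}([0,1])$ and $L_{M_{\theta'}}([0,1])$ are isomorphic if and only if $\theta_k=\theta'_k$ for all but finitely many $k$. In particular, this family contains continuum many isomorphic types.
\end{theorem}

\begin{proof}
Let $X_1$ and $X_2$ be the spaces $L_{M_\theta}$ over the two halves of $[0,1]$, and define $Y_1$ and $Y_2$ in the same way from $M_{\theta'}$. A measure-preserving map identifies $X_1^\infty$ with $L_{M_\theta}((0,\infty))$. By Lemma~\ref{lem:OrliczClose}, these five spaces are Mazur-close to one another. The first assertion follows from Corollary~\ref{cor:two}.

If $\theta$ and $\theta'$ differ in finitely many places, then $\gamma_\theta-\gamma_{\theta'}$ is bounded, and the two spaces coincide. Conversely, if the spaces are isomorphic, then their norms are equivalent by Theorem~\ref{thm:JMST}. In $L_{M_\theta}([0,1])$, the indicator function of a set of measure $e^{-w}$, $w\ge0$, has norm $e^{-\gamma_\theta(w)}$. So $\gamma_\theta-\gamma_{\theta'}$ is bounded on $[0,\infty)$, and Lemma~\ref{lem:inequivalent} applies.
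\end{proof}

The homeomorphisms between nonisomorphic members of this family cannot be made bi-Lipschitz. Indeed, separable reflexive spaces that are Lipschitz equivalent and isomorphic to their squares are linearly isomorphic \cite{HM}.

\section{The uniform structure of variable exponent Lebesgue spaces}\label{sec:variable}\noindent
Given an exponent $P$ over a nonatomic measure space, we put
\[
R^\sharp(P)=\begin{cases}\{1\}&\text{if $P=1$ almost everywhere,}\\R(P)\cup\{2\}&\text{otherwise.}\end{cases}
\]
We will use that $\ell_r$ is isomorphic to a complemented subspace of $L_P$ for every $r\in R^\sharp(P)$. See \cite[Proposition~4.4]{HR} for $r\in R(P)$, and \cite[Theorem~5.4]{AB} for $r=2$. Ansorena and Bello \cite{AB} proved that no other $\ell_r$ has this property. We extend their result to coarse retracts. As in their argument, $F$ rules out the exponents below $r$, and $G$ rules out those above $r$.

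\begin{proposition}\label{prop:range}
Let $Q$ be an exponent over a nonatomic measure space, and let $1\le r<\infty$. If $\ell_r$ is a coarse retract of $L_Q$, then $r\in R^\sharp(Q)$.
\end{proposition}

\begin{proof}
Suppose first that $r=2$. We must exclude that $Q=1$ almost everywhere. In that case, Lemma~\ref{lem:linear} would give a constant $L$ and, for every $n$, operators $T\colon\ell_2^n\to L_1$ and $S\colon L_1\to\ell_2^n$ with $\norm{S}\norm{T}\le2L^2$ and $\tr(ST)\ge n/4$. By Grothendieck's theorem, the Hilbert--Schmidt norm of $ST$ is at most $2K_GL^2$. So $n/4\le2K_GL^2\sqrt n$, which fails for $n$ large.

Now suppose that $r\ne2$, and assume by contradiction that $\abs{Q-r}\ge\delta>0$ almost everywhere. Put $A=\{Q<r\}$, $B=\{Q>r\}$ and $\varphi(\omega,t)=t^{Q(\omega)}$. We apply Proposition~\ref{prop:pair} to $E=\ell_r$. Denoting conjugate indices by primes, \ref{it:c} gives
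\[
F(k^{-1/r})\le\frac1k,\qquad G(k^{-1/r'})\le\frac1k,\qquad k\in\NN.
\]
For $0<t\le1$ we have $t^{r-\delta}\rho_\varphi(u_m\chi_A)\le\rho_\varphi(tu_m)$. We take $t=k^{-1/r}$ and use \ref{it:b} to obtain
\[
\limsup_m\rho_\varphi(u_m\chi_A)\le\inf_kk^{(r-\delta)/r-1}=0.
\]
If $\omega\in B$, then $\varphi^*(\omega,s)$ is a constant multiple of $s^{Q(\omega)'}$, and $Q(\omega)'\le q:=(r+\delta)'<r'$. Hence, in the same way,
\[
\limsup_m\rho_{\varphi^*}(v_m\chi_B)\le\inf_kk^{q/r'-1}=0.
\]
Let $\lambda\ge1$. We apply Young's inequality to $\lambda u_m$ and $v_m/\lambda$ on $A$, and to $u_m/\lambda$ and $\lambda v_m$ on $B$. By \ref{it:a} and convexity,
\[
c\le\int u_mv_m\,d\mu\le\lambda^r\rho_\varphi(u_m\chi_A)+\frac2\lambda+\lambda^q\rho_{\varphi^*}(v_m\chi_B).
\]
Letting $m\to\infty$ and then $\lambda\to\infty$, we reach a contradiction.
\end{proof}

Perturbations of the exponent like those in the next lemma were used in the model theory of Nakano spaces by Ben Yaacov \cite{BY}.

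\begin{lemma}\label{lem:NakanoClose}
Let $P$ and $Q$ be exponents over nonatomic measure spaces $(\Omega,\mu)$ and $(\Lambda,\nu)$. If $R(P)=R(Q)$, then $L_P\asymp L_Q$.
\end{lemma}

\begin{proof}
Fix $\varepsilon>0$. Choose $0<t_0<\dots<t_m$ such that $R(P)\subseteq(t_0,t_m)$, $t_{j}/t_{j-1}\le e^\varepsilon$ for all $j$, and the sets $P^{-1}(t_j)$ and $Q^{-1}(t_j)$ are null. Put $I_j=(t_{j-1},t_j)$. Each of the sets $P^{-1}(I_j)$ and $Q^{-1}(I_j)$ is nonnull if and only if $I_j$ meets $R(P)$. Any two nonzero nonatomic standard measure spaces admit a bijection that preserves null sets in both directions. Hence there is such a bijection $\sigma\colon\Lambda\to\Omega$ that maps $Q^{-1}(I_j)$ onto $P^{-1}(I_j)$ for every $j$. By \eqref{eq:kappa}, the function $s\mapsto\log\kappa_y(e^s)$ is affine, with slope $P(\sigma(y))/Q(y)\in[e^{-\varepsilon},e^\varepsilon]$.
\end{proof}

\begin{theorem}\label{thm:variable}
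Let $P$, $Q\colon[0,1]\to[1,\infty)$ be bounded measurable functions. The following are equivalent.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item $L_P$ and $L_Q$ are uniformly homeomorphic.
\item $L_P$ and $L_Q$ are coarse Lipschitz equivalent.
\item $R^\sharp(P)=R^\sharp(Q)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We know that (i) implies (ii). Assume (ii), and let $r\in R^\sharp(P)$. Then $\ell_r$ is complemented in $L_P$, so it is a coarse retract of $L_Q$. By Proposition~\ref{prop:range}, $r\in R^\sharp(Q)$. By symmetry, (iii) holds.

Assume (iii). There is nothing to prove if $R^\sharp(P)=\{1\}$. Otherwise $\ell_2$ is complemented in both spaces, whence $L_P\simeq L_P\oplus L_2$ and $L_Q\simeq L_Q\oplus L_2$. These sums are variable exponent Lebesgue spaces over an interval, and their exponents have essential range $R^\sharp(P)$. So we may assume that $R(P)=R(Q)$.

Let $(I_j)_{j=1}^\infty$ list the open intervals with rational endpoints that meet $R(P)$, in such a way that each one appears both with an odd index and with an even index. Choose nonnull sets $B_j\subseteq P^{-1}(I_j)$ with $\abs{B_{j+1}}\le\abs{B_j}/3$. The sets $B_j\setminus\bigcup_{i>j}B_i$ are nonnull and pairwise disjoint. Let $\Omega_1$ be the union of those with $j$ odd, and let $\Omega_2$ be its complement. The restrictions of $P$ to $\Omega_1$ and to $\Omega_2$ both have essential range $R(P)$. This gives a decomposition $L_P=X_1\oplus X_2$, and we decompose $L_Q=Y_1\oplus Y_2$ in the same way.

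The spaces $X_1$, $X_2$, $Y_1$, $Y_2$ and $X_1^\infty$ are variable exponent Lebesgue spaces over nonatomic measure spaces, and their exponents have the same essential range. Lemma~\ref{lem:NakanoClose} and Corollary~\ref{cor:two} yield (i).
\end{proof}

\begin{example}
The uniform classification is strictly coarser than the linear one. Let $P(x)=1+x$ and $Q(x)=\max\{1,2x\}$ for $0\le x\le1$. Both exponents have essential range $[1,2]$, so $L_P$ and $L_Q$ are uniformly homeomorphic. The bands of $L_P$ over the intervals $(2^{-j},2^{1-j}]$, $j\in\NN$, are reflexive and form a boundedly complete decomposition. Hence $L_P$ has the Radon--Nikod\'ym property. The space $L_Q$ fails this property, because it contains $L_1$.
\end{example}

\end{document}
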